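\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tube}[1]{{]#1[}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Res}{Res}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}

\begin{document}

\centerline{\bf Tannaka groups as Galois monodromy groups for perverse}
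\smallskip
\centerline{\bf sheaves on abelian varieties over number fields}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}\noindent
Let $X_0$ be an abelian variety over a number field, with good reduction at
some place above $\ell$, and let $K_0$ be a pure $\ell$-adic perverse sheaf of
geometric origin on $X_0$. We show that, for most characters $\chi$ of
$\ell$-power order, the Zariski closure of the Galois action on
$H^0(X,K\otimes L_\chi)$ contains the derived group of the Tannaka group that
convolution attaches to $K$. Neither $X_0$ nor $K_0$ has to be general or to
move in a family. This yields a generic vanishing theorem for Tate classes in
every codimension. It also shows that the Fano surface of every smooth cubic
threefold over a number field gives Galois representations of type $E_6$.
The main step determines the Galois invariants of the Fourier transform of $K$,
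by tilting the perfectoid cover of an abelian variety.
\end{abstract}

\bigskip
The generic vanishing theorems of Kr\"amer--Weissauer [KrW], Schnell [Sch] and
Weissauer [W] concern a perverse sheaf $K$ on an abelian variety $X$ and its
twists $K_\chi=K\otimes L_\chi$ by local systems of rank one. For general
$\chi$, the cohomology of $K_\chi$ lies in degree zero. By [EK] and [RS] this is
now known in every characteristic. The purpose of these theorems, stressed in
[W], is to make convolution the tensor product of a Tannakian category. In
characteristic zero a semisimple $K$ thus has a reductive Tannaka group
$G(K)\subset GL(H^0(X,K_\chi))$. We write $G^*(K)$ for the derived group of its
identity component.

\medskip
If $X$ and $K$ are defined over a field $\kappa$, a Galois group acts on the
same vector space, and one wants to know whether $G^*(K)$ describes this action.
The comparison was begun in [KrW2]. The Galois action normalizes $G(K)$, which
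bounds its image from above [LS]. The general lower bounds known so far all need
an additional parameter. Over finite fields, the Frobenius classes
equidistribute in the Tannaka group as $\chi$ varies [Ka], [FFK]. If $K$ moves
in a nonconstant family, the geometric monodromy of the family is often as large
as possible, by Lawrence--Sawin [LS]; see also [JKLM], [Li], [KLM]. Hilbert
irreducibility then gives members of the family with large Galois image for a
given $\chi$, but says nothing about a prescribed member. Here we prove the lower
bound for a prescribed sheaf over a number field.

\medskip
Let $T$ be the $\ell$-adic Tate module of $X$. A statement holds for {\it most}
characters of $\ell$-power order if the exceptions lie in finitely many cosets
$\chi_i\cdot\{\chi : \chi|_{T_i}=1\}$, for nonzero saturated submodules
$T_i\subset T$. Unlike in [KrW], the $T_i$ are not required to come from abelian
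subvarieties.

\bigskip
{\bf Main Theorem}. {\it Let $X_0$ be an abelian variety over a number field
$\kappa$, with good reduction at some place above $\ell$. Let $K_0$ be a pure
perverse $\Q_\ell$-sheaf of geometric origin on $X_0$. Then for most characters
$\chi$ of $\ell$-power order, the Zariski closure of the image of
$\Gal(\overline\kappa/\kappa(X[\ell^\infty]))$ in $GL(H^0(X,K_\chi))$ contains
$G^*(K)$. If $\End(X)\otimes\Q_\ell$ is a division algebra, for instance if
$\End(X)=\Z$, there are only finitely many exceptions.}

\medskip
For subvarieties the upper and the lower bound meet.

\begin{Corollary}\label{sub}
Let $Y_0\subset X_0$ be a geometrically irreducible subvariety with trivial
stabilizer. For most $\chi$ of $\ell$-power order, the Galois representation
$IH^{\dim Y}(Y,L_\chi)$ is irreducible under every open subgroup, and the derived
group of its connected monodromy group is $G^*(IC_Y)$.
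\end{Corollary}

So each known computation of such a Tannaka group becomes a computation of Galois
monodromy. For a smooth ample hypersurface with trivial stabilizer and
$\dim X\geq 4$ one gets the full group $SL$, $SO$ or $Sp$, by [LS]. For the Fano
surface of any smooth cubic threefold over a number field one gets $E_6$ in its
representation of dimension $27$, by [Kr].

\medskip
A second consequence concerns {\it Tate classes}, that is, classes fixed by an
open subgroup of the Galois group.

\medskip
{\bf Vanishing Theorem for Tate classes}. {\it Let $X_0$ and $\ell$ be as above,
and let $f\colon Y_0\to X_0$ be a morphism from a smooth projective variety of
pure dimension $>0$. There is a finite set $\Sigma\subset X$, empty if $f$ is
finite, such that for most $\chi$ of $\ell$-power order all Tate classes in all
$H^{2i}(Y,f^*L_\chi)(i)$ are supported on $f^{-1}(\Sigma)$.

Suppose that $f$ is finite and that $\End(X)\otimes\Q_\ell$ is a division algebra.
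Then all Tate classes on the covers $Y_n=Y\times_{X,[\ell^n]}X$ come from one cover
$Y_{n_0}$. In particular, the Picard numbers of the $Y_n$ are bounded, and the Tate
conjecture for $Y_{n_0}$ implies it for all $Y_n$.}

\medskip
The closest earlier result of this kind seems to be [MW], on Mordell--Weil groups
in unramified abelian extensions of function fields. Our theorems also apply after a
twist by a fixed character of order $n$ prime to $\ell$, since such a twist of $K$ is
a summand of $[n]_*[n]^*K$. We do not prove uniformity in this twist, and we do not
treat primes $\ell$ above which the reduction is always bad.

\medskip
As in [W], we study the Fourier transform of $K$ over the Iwasawa algebra of $T$,
following Gabber and Loeser [GL]. The central statement is theorem~\ref{stable}: every
Galois stable subspace of its generic fiber is stable under $G^*(K)$. Hecke
characters reduce this to a statement on invariant vectors, and that is reduced to
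proposition~\ref{local} over an $\ell$-adic field. There we use that the perfectoid
cover of an abelian variety with good reduction tilts to the cover of its special
fiber (see [Bl]), a fact applied by Qiu [Q] to Manin--Mumford problems. To an
invariant class we attach an analytic function on the tilt, in the spirit of Coleman's
power series [Co]. Galois invariance forces this function to be algebraic over the
special fiber, and this is incompatible with ramification of $K$. The use of normal
subgroups of the Tannaka group follows [LS], [JKLM] and [Li], and the use of
homotheties is borrowed from proofs of the Manin--Mumford conjecture.

\bigskip
{\it Setting}. Let $k\subset\mathbb C$ be the algebraic closure of $\kappa$. Objects
over $\kappa$ carry an index $0$, which is dropped after base extension to $k$. We
assume $g=\dim X>0$ and good reduction at some place above $\ell$. Put
$\Gamma=\Gal(k/\kappa)$, and let $\Gamma_\infty$ be the kernel of its action on $T$.
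Put $\Lambda=\overline\Q_\ell$ and fix an embedding $k\subset\Lambda$. Characters
take values in $\Lambda^*$. A {\it torsion character} is a character of $T$ of finite
order, and $\Gamma_\chi$ is its stabilizer.

Sheaves have coefficients in $\Q_\ell$, but the {\it constituents} of a perverse sheaf
are its simple subquotients over $\Lambda$. A perverse sheaf $K$ is {\it negligible}
if its Euler characteristic $e(K)$ is zero, {\it clean} if no constituent is
negligible, and {\it punctual} if its support is finite. If $K$ is semisimple, $K_0$
splits canonically into a negligible and a clean part, and the clean part splits into
a punctual part and a part without punctual constituents.

Let ${\bf P}_w$ consist of the subquotients of finite direct sums of perverse sheaves
${}^pH^i(Rf_*\Q_\ell)(m)$, where $f\colon Y_0\to X_0$ has smooth projective source and
$i-2m=w$. This is what we mean by {\it pure of geometric origin}. Objects of
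${\bf P}_w$ are semisimple over $k$, by the decomposition theorem [BBD]. Write
$K\star P$ for the clean part of ${}^pH^0$ of the convolution $K*P$, and
$K^\vee=[-1]^*DK$. Then ${\bf P}_w\star{\bf P}_{w'}\subset{\bf P}_{w+w'}$,
${\bf P}_w^\vee={\bf P}_{-w}$, and $[a]_*{\bf P}_w\subset{\bf P}_w$ for integers
$a\neq0$. For $K_0\in{\bf P}_w$ and a torsion character $\chi$, the
$\Gamma_\chi$-module $H^0(X,K_\chi)$ is a subquotient of the corresponding sum
\begin{equation}\label{ambient}
\textstyle\bigoplus H^i(Y,f^*L_\chi)(m).
\end{equation}
By the theorems of Faltings and Deligne, this sum is Hodge--Tate at the places above
$\ell$ and pure of weight $w$, and its Frobenius polynomials have coefficients in
$\Q(\mu_{\ell^\infty})$. Its dimension is bounded independently of $\chi$, since
$Y(\mathbb C)$ is a finite cell complex.

We use Bogomolov's theorem [Bo] that the image of a Hodge--Tate representation of
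$\Gamma$ is open in the $\Q_\ell$-points of its Zariski closure. For a direct sum of
pure representations this closure contains the cocharacter defined by the weights,
because a multiplicative relation between Frobenius eigenvalues implies the same
linear relation between their weights. Since $T$ has weight $-1$, we obtain:

\smallskip
(B) {\it Every $a\in\Z_\ell^*$ close to $1$ lies in $\Gamma/\Gamma_\infty\subset GL(T)$,
as a homothety. If $\psi$ is a character of an open subgroup of $\Gamma/\Gamma_\infty$
that is Hodge--Tate and pure of weight $w$, then $\psi(a)=a^{-w}$ for $a$ close to $1$.}

\medskip
{\it Fourier transform}. Put $\Omega=\Z_\ell[[T]]$ and $R=\Omega[1/\ell]$, and let $Q$ be
their fraction field. Let $I\subset\Omega$ be the augmentation ideal. Multiplication by
$a$ on $T$ induces an endomorphism $[a]$ of $\Omega$, and we put $\iota=[-1]$. The
sheaves $[\ell^n]_*\Z_\ell$, with the trace maps, define an $\Omega$-local system $L_X$
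of rank one. The Fourier transform $\cF(K)=R\Gamma(X,K\otimes L_X)$ is formed with an
integral model of $K$, after which $\ell$ is inverted. It is a perfect complex over $R$
whose derived fiber at $\chi$ is $R\Gamma(X,K_\chi)$. It takes convolution to tensor
product [GL], [W], and
$$\cF([a]_*K)=\cF(K)\otimes_{R,[a]}R .$$
If $K$ comes from $K_0$, then $\Gamma$ acts continuously and semilinearly on its
cohomology, compatibly with these identifications. The subgroup $\Gamma_\infty$ acts
linearly. Put
$$M(K)=H^0(\cF(K)),\qquad \omega(K)=M(K)\otimes_RQ .$$

\medskip
{\it Spectrum}. For perverse $K$, let $\cS(K)\subset\Spec R$ be the closed set outside
which $\cF(K)$ is a vector bundle in degree $0$. It has codimension $\geq2$, and $M(K)$
is reflexive if $K$ is semisimple and clean [Sch]. These results are proved over the
group ring of $\pi_1(X(\mathbb C))$, and pass to $R$ by flat base change. For a
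perverse $\F_\ell$-sheaf the transform has no cohomology in negative degrees
[BSS, \S2].

The torsion characters are Zariski dense in $\Spec R$. By Monsky's theorem [Mo] (see
also [Sb]), the torsion characters in a closed subset $Z$ form a finite union of cosets
$\chi_i\cdot\{\chi:\chi|_{T_i}=1\}$ with $T_i$ saturated. Necessarily the rank of $T_i$
is at least the codimension of $Z$. So whatever holds on a dense open subset of
$\Spec R$ holds for most torsion characters.

\medskip
{\it Tannaka groups}. The clean semisimple perverse sheaves on $X$ form a Tannakian
category under $\star$ [KrW], and $\omega$ is a fiber functor over $Q$. From now on
$G(K)\subset GL(\omega(K))$ denotes the Tannaka group of the clean part of $K$ for this
functor. By the K\"unneth formula and duality, the spectrum of every object generated by
$K$ lies in $\cS(K)$. So $\omega$ extends to a fiber functor over the complement of
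$\cS(K)$, and $G^*(K)$ extends to a group scheme there that is constant locally for the
flat topology. Its fiber at $\chi$ is the group in the main theorem. The reductive
group $G(K)$ is determined by its invariants in tensor spaces. These come from the
summands supported at $0$, which are defined over $\kappa$. Hence $\Gamma$ normalizes
$G(K)$ and $G^*(K)$.

When several sheaves occur, $G^*$ denotes the group of their direct sum. It surjects onto
the group of each object they generate. We need the following fact.

\smallskip
(P) {\it The $G^*$-invariants in $\omega(P)$ are given by the punctual part of $P$.}

\smallskip\noindent
Indeed, punctual objects have commutative groups. Conversely, suppose that
$G(P)^\circ$ is a torus. By [W2, thm.~2 and \S2], $G([n]_*P)=G(P)^\circ$ for a suitable
$n$. So the constituents of $[n]_*P$ are invertible, and invertible objects are
skyscraper sheaves [KrW], [W2].

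\medskip
{\it Invariant classes}. The following local statement carries the main weight of the
argument. Its proof is given last.

\begin{Proposition}\label{local}
Let $F$ be a complete discretely valued field of characteristic $0$ with algebraically
closed residue field of characteristic $\ell$, and let $C$ be its completed algebraic
closure. Let $B_0$ be an abelian variety over $F$ of dimension $d>0$ with good reduction,
and let $\cV$ be a smooth $\Q_\ell$-sheaf on a nonempty affine open $U_0\subset B_0$.
Write $U\subset B$ for the base extensions to $C$. Suppose that $H^d(U,\cV\otimes L_B)$
contains a nonzero $\Gal(\overline F/F)$-invariant class. Then $\cV|_U$ has a nonzero
smooth subsheaf that extends to a smooth sheaf on $B$.
\end{Proposition}

To apply it to sheaves with smaller support, we pass to a power of $X$.

\begin{Lemma}\label{chart}
For an irreducible subvariety $Y\subset X$ there are $N\geq1$ and a homomorphism of abelian
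varieties $\mu\colon X^N\to B$ such that $Y^N\to B$ is surjective and generically finite.
\end{Lemma}

{\it Proof}. Let $A$ be a simple abelian variety of dimension $a$ over an algebraically
closed field $k'\supset k$. Let $z_1,\dots,z_N$ be points of $A$ in a large extension
field, independent over $k'$, with transcendence degrees $t_j$ of sum $sa$. We claim that
$s$ integral linear combinations of the $z_j$ form a generic point of $A^s$ over $k'$.

Irreducible subvarieties of $A$ satisfy $\dim(Z+Z')=\min(\dim Z+\dim Z',a)$ [De, ch.~8].
If $s>0$, take the least $j$ with $t_1+\dots+t_j\geq a$. Then $z=z_1+\dots+z_j$ is a
generic point of $A$. Moreover $z-z_j$ has transcendence degree $t_1+\dots+t_{j-1}$, so
$z_1,\dots,z_{j-1}$ are algebraic over $k'(z,z_j)$. Over the algebraic closure of $k'(z)$,
the points $z_j,\dots,z_N$ are therefore independent of total transcendence degree
$(s-1)a$. The claim follows by induction on $s$.

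After an isogeny, $X=X_1\times\dots\times X_r$ with simple factors. Let $N$ be divisible by
all $\dim X_i$, and let $y^1,\dots,y^N$ be independent generic points of $Y$. Let $k_i$ be
the algebraic closure of the field generated over $k$ by their first $i$ coordinates. Over
$k_{i-1}$, the points $y_i^1,\dots,y_i^N$ of $X_i$ are independent and have equal
transcendence degrees, so the claim applies to them. The resulting linear combinations, for
all $i$ together, form a generic point of a product $B$ of powers of the $X_i$. Its dimension
is the transcendence degree $N\dim Y$ of $k_r$. \qed

\begin{Proposition}\label{inv}
Let $K_0$ be a perverse sheaf on $X_0$ such that $K$ is semisimple, clean, and without
punctual constituents. Then $M(K)$ contains no $\Gamma$-stable $\Q_\ell$-line.
\end{Proposition}

{\it Proof}. Suppose that $\xi$ spans such a line. After twisting $K_0$ by a character of
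$\Gamma$, the class $\xi$ is invariant. After enlarging $\kappa$ and projecting to a summand,
all constituents have the same support $Y$, of positive dimension. Take $N$ and $\mu$ from
lemma~\ref{chart}, defined over $\kappa$, and put $d=\dim B$. Choose an affine open
$U\subset B$ over $\kappa$ such that its preimage $j\colon Y'\hookrightarrow Y^N$ is finite
\'etale over $U$, and $K^{\boxtimes N}|_{Y'}=\cV[d]$ with $\cV$ smooth.

The map $K^{\boxtimes N}\to Rj_*\cV[d]$ is an injection of perverse sheaves. So it induces an
injection on $H^0$ for all twists outside the spectrum of its cokernel. As $M(K)$ is torsion
free, the specialization of $\xi^{\boxtimes N}$ to $H^d(Y',\cV\otimes L_\psi)$ is therefore
nonzero for a Zariski dense set of torsion characters $\psi$ of $T^N$.

Fix such a $\psi$. The map $[t]\mapsto\psi(t)[\mu t]$ of completed group rings takes
$\xi^{\boxtimes N}$ to a class in $H^d(U,\mu_*(\cV\otimes L_\psi)\otimes L_B)$. This class is
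invariant under an open subgroup of $\Gamma$. It is nonzero, since its value at the trivial
character is nonzero. Being a quotient of $X^N$, the variety $B$ has good reduction at a place
above $\ell$. We apply proposition~\ref{local} over the completed maximal unramified extension
of the local field, viewing our $\Q_\ell(\psi)$-sheaf as a $\Q_\ell$-sheaf. It shows that the
kernel of $\pi_1(U)\to\pi_1(B)$ has nonzero invariants on $\mu_*(\cV\otimes L_\psi)$. Over
$\Lambda$, this sheaf thus contains a character $\phi$ of $\pi_1(B)$. By adjunction, $\cV$
contains the character $\psi^{-1}\mu^*\phi$ of $\pi_1(Y')$.

Let $A$ be the abelian subvariety generated by $Y-Y$, and let $E$ be the identity component of
$A^N\cap\ker\mu$. The image of $\pi_1(Y')$ is open in $\pi_1(A^N)$, and $\cV$ contains only
finitely many characters. So our characters $\psi$ have only finitely many restrictions to a
fixed open subgroup of $\pi_1(E)$. As they are dense, $E=0$. Hence $N\dim A\leq d=N\dim Y$, and
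$Y$ is a translate of $A$. But then $K^{\boxtimes N}$ has a constituent that is a shifted local
system on a translate of $A^N$, and so is negligible. This is impossible, because its
constituents are external products of constituents of $K$. \qed

\medskip
{\it Stable lines}. Let $P_0\in{\bf P}_w$ be clean, and consider a $\Gamma$-stable $Q$-line in
$\omega(P)$. Its intersection with $M(P)$ is a saturated submodule of a reflexive module. So it
is reflexive of rank one, and of the form $R\xi$ because $R$ is factorial. Thus
$$\sigma(\xi)=c_\sigma\,\xi,\qquad c_{\sigma\tau}=c_\sigma\,\sigma(c_\tau).$$
The group $\Gamma$ preserves a nonzero finitely generated $\Omega$-submodule of $R\xi$, so $c$
is a continuous cocycle with values in $\Omega^*$. For a torsion character $\chi$, the formula
$\psi_\chi(\sigma)=\chi(c_\sigma)$ defines a character of $\Gamma_\chi$. Our aim is to show that
$c\cdot\iota(c)$ is cohomologous to a character of $\Gamma$.

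\begin{Lemma}\label{weights}
Each $\psi_\chi$ is Hodge--Tate and pure of some weight $w(\chi)\leq w$. Outside a closed subset
$Z\subset\Spec R$ of codimension $\geq2$ it is a subrepresentation of $H^0(X,P_\chi)$, and then
$w(\chi)=w$.
\end{Lemma}

{\it Proof}. Let $\fm\subset R$ be the kernel of $\chi$. The module $M(P)$ injects into its
$\fm$-adic completion, which is $\varprojlim H^0(\cF(P)\otimes^LR/\fm^j)$. So $R\xi/\fm\xi$ is a
subquotient of one of these groups. Hence $\psi_\chi$ is a subquotient of
$H^0(X,P_\chi)\otimes{\rm Sym}^iT$ for some $i\geq0$, and this is Hodge--Tate and pure of weight
$w-i$. For $Z$ take the union of $\cS(P)$ and the zero locus of $\xi$. The latter contains no
divisor, as $R\xi$ is saturated. \qed

\begin{Lemma}\label{hecke}
For $\sigma\in\Gamma_\infty$, the product $c_\sigma\,\iota(c_\sigma)$ lies in $\Z_\ell^*$.
\end{Lemma}

{\it Proof}. Let $r$ bound the dimension of (\ref{ambient}) for $P$, and put
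$\Delta=\Gal(k/\Q(\mu_{\ell^\infty}))$. Let $\chi\notin Z$ be a torsion character. Being
Hodge--Tate, $\psi_\chi$ belongs to an algebraic Hecke character [Se, ch.~III]. We view its
infinity type as a function $t\colon\Gal(k/\Q)\to\Z$. Conjugating the values of a Hecke
character translates $t$ on the left, and conjugating its argument translates $t$ on the right.
Two characters have the same type if and only if their ratio has finite order on their common
domain.

Conjugate the values of $\psi_\chi$ by any $r+1$ elements of $\Delta$. At almost all Frobenius
elements, these conjugates take values among the eigenvalues on (\ref{ambient}), because $\Delta$
fixes the Frobenius polynomials. So two of them agree there. By Chebotarev's theorem,
$\Gamma_\chi$ is the union of the kernels of their ratios, and one of these kernels is open.
Hence $t$ has at most $r$ left translates under $\Delta$, and it is left invariant under
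$\theta^{r!}$ for all $\theta\in\Delta$. The set of these powers is stable under conjugation in
$\Gal(k/\Q)$. So $t$ is also right invariant under them.

Now let $s=\theta^{r!}$ with $\theta\in\Delta\cap\Gamma$, and put
$u=s(c_\sigma)/c_\sigma\in1+I$. The cocycle relation gives $s(c_\sigma)=c_{s\sigma s^{-1}}$.
Therefore $\chi(u)=\psi_\chi(s\sigma s^{-1})/\psi_\chi(\sigma)$ is a root of unity. It has
$\ell$-power order, being congruent to $1$. Applying the automorphism $\zeta\mapsto\zeta^{-1}$ of
$\Q_\ell(\mu_{\ell^\infty})$ gives $\chi(\iota u)=\chi(u)^{-1}$. This holds for a dense set of
$\chi$, so $u\,\iota(u)=1$. In other words, $s$ fixes $c_\sigma\,\iota(c_\sigma)$.

The elements $s$ generate an open subgroup of the image of $\Delta\cap\Gamma$ in $GL(T)$, as this
image is an $\ell$-adic Lie group. By Ribet [Ri], $X(\kappa'(\mu_{\ell^\infty}))$ has finite
torsion for every number field $\kappa'\supset\kappa$. So this subgroup has no finite orbit on
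$T\setminus\{0\}$. By lemma~\ref{measure} of the appendix, its invariants in $\Omega$ are the
constants. \qed

\begin{Lemma}\label{cob}
There is $b\in\Omega^*$ with $c_\sigma\,\iota(c_\sigma)=\psi_1(\sigma)^2\,\sigma(b)/b$ for all
$\sigma\in\Gamma$.
\end{Lemma}

{\it Proof}. Put $c'_\sigma=c_\sigma\,\iota(c_\sigma)\,\psi_1(\sigma)^{-2}$. This element of $1+I$
is fixed by $\iota$, so it lies in $1+I^2$. By lemma~\ref{hecke}, $c'$ is a cocycle on
$\Gamma/\Gamma_\infty$. Put
$$\delta(\chi)=2w-w(\chi)-w(\chi^{-1}).$$
By lemma~\ref{weights} we have $\delta\geq0$, and $\delta=0$ outside $Z\cup\iota Z$. The character
$\chi\circ c'$ of $\Gamma_\chi$ is Hodge--Tate of weight $\delta(1)-\delta(\chi)$.

Choose a homothety $\gamma\in\Gamma/\Gamma_\infty$ with factor $a\in1+\ell^2\Z_\ell$, $a\neq1$, and
put $u=c'_\gamma$. Since $c'_{\gamma^e}=\prod_{j<e}\gamma^j(u)$, statement (B) shows:
\begin{equation}\label{mean}
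\text{the mean of $\log\chi(u)$ over the $\gamma$-orbit of $\chi$ is }\
(\delta(\chi)-\delta(1))\log a .
\end{equation}
Let $\lambda={\rm Log}(u)=\log u-\ell^{-1}[\ell]\log u$. By lemma~\ref{log}, it lies in $I^2$.

We claim that $\delta(\chi_0)=0$ for every torsion character $\chi_0$. The torsion characters in
$Z\cup\iota Z$ form finitely many cosets, for submodules $T_i$ of rank $\geq2$. The surjections
$T\to\Z_\ell^2$ through which $\chi_0$ factors form a nonempty $\ell$-adically open set. So one of
them has rank two on every $T_i$. Let $\Xi$ be the group of torsion characters that factor through
it. Then $\delta$ has finite support on $\Xi$; let $\delta_\Xi$ be the sum of its values there. By
(\ref{mean}), the sums $s_n=\sum_{\chi\in\Xi[\ell^n]}\log\chi(u)$ converge $\ell$-adically to
$\delta_\Xi\log a$. On the other hand, orthogonality of characters gives
$$s_n-\ell s_{n-1}=\sum_{\chi\in\Xi[\ell^n]}\chi(\lambda)\ \in\ \ell^{2n}\Z_\ell .$$
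Hence $(1-\ell)\,\delta_\Xi\log a=0$. As $\delta\geq0$, the claim follows.

So all the means (\ref{mean}) vanish, and the same then holds for $\chi(\lambda)$. By Fourier
inversion, the image of $\lambda$ in $\Z_\ell[T/\ell^n]$ has sum zero over each $\gamma$-orbit, and
so lies in the image of $\gamma-1$. By compactness, $\lambda=(\gamma-1)\nu$ for some $\nu\in\Omega$.
We may assume $\nu\in I$. Since $\gamma$ acts on the torsion free group $I^j/I^{j+1}$ by $a^j$, we
get $\nu\in I^2$. Lemma~\ref{log} gives $b\in1+I^2$ with ${\rm Log}(b)=\nu$, and then
$u=\gamma(b)/b$.

The cocycle $c'_\sigma\,b/\sigma(b)$ is trivial at the central element $\gamma$, so its values are
fixed by $\gamma$. By the action on $I^j/I^{j+1}$, they are equal to $1$. \qed

\begin{Theorem}\label{stable}
For $P_0\in{\bf P}_w$, every $\Gamma$-stable $Q$-subspace of $\omega(P)$ is stable under $G^*(P)$.
\end{Theorem}

{\it Proof}. We may assume that $P$ is clean. The top exterior power of a stable subspace is a
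stable line in the transform of a convolution power of $P$. So it suffices to treat a line $Q\xi$
as above. Let $\iota\xi$ be the image of $\xi$ in $M([-1]_*P)=M(P)\otimes_{R,\iota}R$, and put
$P'=P\star[-1]_*P$. The vector $b^{-1}\xi\otimes\iota\xi\in\omega(P')$ is regular outside codimension
two, so it lies in $M(P')$. By lemma~\ref{cob} it spans a $\Gamma$-stable $\Q_\ell$-line. By
proposition~\ref{inv} it belongs to the punctual part of $P'$. So $G^*$ fixes $\xi\otimes\iota\xi$,
and hence preserves $Q\xi$. \qed

\begin{Theorem}\label{generic}
For $K_0\in{\bf P}_w$, the Zariski closure $H$ of the image of $\Gamma_\infty$ in $GL(\omega(K))$
contains $G^*(K)$.
\end{Theorem}

{\it Proof}. Put $P=K\star K^\vee$, so that $\omega(P)=\End(\omega(K))$. The Lie algebras $\fg$ of
$G^*(K)$ and $\fh$ of $H$ are $\Gamma$-stable subspaces of $\omega(P)$. So $[\fh,\fg]\subset\fg$,
and theorem~\ref{stable} gives $[\fg,\fh]\subset\fh$. Thus $\fg\cap\fh$ is an ideal of $\fg$. Let
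$\fa$ be the complementary ideal. It is $\Gamma$-stable, and $[\fh,\fa]\subset\fa\cap\fh=0$. So
$\Gamma_\infty$ acts on $\fa$ through a finite group. After enlarging $\kappa$, it acts trivially.
Suppose that $\fa\neq0$.

By (B), there are infinitely many integers $a>0$ such that some $\gamma\in\Gamma$ acts on $T$ by $a$.
Then $v\otimes q\mapsto q\,\gamma(v)$ is a $Q$-linear isomorphism $\fa\otimes_{Q,[a]}Q\to\fa$. It
commutes with $\Gamma$, because $\gamma$ is central modulo $\Gamma_\infty$. Its graph is a
$\Gamma$-stable subspace of $\omega([a]_*P\oplus P)$, so it is $G^*$-stable by theorem~\ref{stable}.
Hence $\omega(P)$ and $\omega([a]_*P)$ have a nontrivial irreducible representation of $G^*$ in
common, after extension of scalars. So there are constituents $P_1,P_3$ of $P$, with $P_1$ not
punctual, and a constituent $P_2$ of $[a]_*P_3$, such that $\omega(P_1^\vee\star P_2)$ has nonzero
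$G^*$-invariants. By (P), $P_2$ is a translate of $P_1$.

By adjunction, $P_3$ is a constituent of $[a]^*P_2$. By Clifford theory, $[a]^*P_2$ is then a direct
sum of some number $n$ of translates of $P_3$. Euler characteristics give
$n\,e(P_3)=a^{2g}e(P_1)\geq a^{2g}$. Let $d>0$ be the dimension of the support of $P_1$. Define the
degree of a perverse sheaf with $d$-dimensional support as the degree of this support for a fixed
polarization, each component being counted with the generic rank. Then
$n\leq\deg[a]^*P_2=a^{2g-2d}\deg P_1$. Hence
$$a^{2d}\leq e(P_3)\deg P_1 .$$
As $P$ has only finitely many constituents, this fails for large $a$. \qed

\medskip
{\it Proof of the main theorem}. Let $r=\dim\omega(K)$. By Jordan's theorem there is $J$ such that
every finite subgroup of $GL_{r^2}(\Lambda)$ has an abelian subgroup of index $\leq J$. The
irreducible representations of such a group have dimension $\leq J$. For a vector space $V$ put
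$t(V)=\End(V)\oplus\End(V)^{\otimes J}$.

By theorem~\ref{generic}, the linear span of $\Gamma_\infty$ in $\End(t(\omega(K)))$ contains the
image of $\fg$. Clearing denominators, the same holds for $V=H^0(X,K_\chi)$ and the fiber $\fg_\chi$,
for all $\chi$ in a dense open subset of $\Spec R\setminus\cS(K)$. For such $\chi$, every
$\Gamma_\infty$-stable subspace of $t(V)$ is $\fg_\chi$-stable. This applies to the Lie algebra
$\fh_\chi$ of the closure of $\Gamma_\infty$ in $GL(V)$. As in the last proof,
$\fg_\chi=(\fg_\chi\cap\fh_\chi)\oplus\fa_\chi$, and $\Gamma_\infty$ acts on the ideal $\fa_\chi$
through a finite group. So $\fa_\chi^{\otimes J}$ is a sum of $\Gamma_\infty$-stable subspaces of
dimension $\leq J$, and these are $\fg_\chi$-stable. If $\fa_\chi\neq0$, the $J$-th power of a highest
root vector generates an irreducible $\fg_\chi$-submodule of dimension $\geq2J+1$. Hence
$\fa_\chi=0$, which proves the first assertion.

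The set of exceptional torsion characters is $\Gamma$-stable and not dense. By Monsky's theorem, its
closure is the closure of finitely many cosets, and $\Gamma$ permutes the maximal ones. So the
corresponding $T_i\neq0$ are stable under an open subgroup. If $\End(X)\otimes\Q_\ell$ is a division
algebra, Faltings' theorem [Fa] forces $T_i=T$, and the cosets are points. \qed

\medskip
{\it Proof of corollary~\ref{sub}}. By [W2, lemma 9], $G^*(IC_Y)$ acts irreducibly. So the identity
component of its normalizer is $G^*(IC_Y)\cdot\mathbb G_m$. For most $\chi$, the connected monodromy
group of $\Gamma_\chi$ lies in this group and contains $G^*(IC_Y)$. \qed

\medskip
{\it Proof of the vanishing theorem}. Let $\Sigma$ be the support of the punctual parts of the sheaves
$K^j={}^pH^j(Rf_*\Q_\ell)$. If $f$ is finite, $Rf_*\Q_\ell[\dim Y]$ is a sum of intersection
complexes with supports of dimension $\dim Y$, so $\Sigma$ is empty. Outside the spectra of the $K^j$
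we have $H^{2i}(Y,f^*L_\chi)=H^0(X,K^{2i}_\chi)$. By the Weil pairing, $\Gamma_\infty$ acts trivially on
$\Q_\ell(1)$. So a Tate class is fixed by an open subgroup of $\Gamma_\infty$, and hence, for most
$\chi$, by $G^*(K^{2i})$. By (P) it comes from the punctual summands of $Rf_*\Q_\ell$, so it is
supported on $f^{-1}(\Sigma)$. If $\End(X)\otimes\Q_\ell$ is a division algebra, the exceptional set is
finite as before. The last assertions then follow from
$H^{2i}(Y_n,\Lambda)=\bigoplus_{\chi^{\ell^n}=1}H^{2i}(Y,f^*L_\chi)$. \qed

\bigskip
It remains to prove proposition~\ref{local}. From here on we use its notation.

\medskip
{\it Preliminary remarks}. 1) Let $B_n$ be $B$, mapped to $B$ by $[\ell^n]$, and let $U_n$ be the
preimage of $j\colon U\hookrightarrow B$. Choose a lattice $\cV^\circ\subset\cV$ on $U_0$. The finitely
generated Iwasawa module $\varprojlim H^d(U_n,\cV^\circ)$ has no $\ell$-torsion, because the transform of
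the perverse sheaf $Rj_*(\cV^\circ/\ell)[d]$ vanishes in degree $-1$. So we may take the invariant class
$\xi$ in this module, and nonzero modulo $\ell$.

Fix $m\geq1$ and put $\cL=(\cV^\circ)^\vee(d)/\ell^m$, a twist of the linear dual. By Poincar\'e duality,
$\xi$ defines a Galois invariant linear form
$$\xi\colon\ \varinjlim H^d(B_n,j_!\cL)\longrightarrow\Z/\ell^m .$$
These forms are compatible as $m$ varies, and the form for $m=1$ is nonzero. We will prove for every $m$:

\smallskip
$(*)$ {\it On some $U_n$, the sheaf $\cL$ has a quotient that is not killed by $\ell^{m-1}$ and extends to a
local system on $B_n$.}

\smallskip\noindent
The kernel of $\pi_1(U_n)\to\pi_1(B_n)$ does not depend on $n$. By $(*)$, its coinvariants on
$(\cV^\circ)^\vee$ are infinite. So its invariants on $\cV$ are nonzero, which is the proposition.

\medskip
Remark 2) Let $\F$ be the residue field of $F$, and let $\bar B_n$ be the special fiber of $B_n$. Since
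$[\ell]$ factors through Frobenius, $\bar B_\infty=\varprojlim\bar B_n$ is a perfect scheme. Let $\K$ be its
function field. The completed limit of the formal abelian schemes over $\cO_F$ is a flat lift of
$\bar B_\infty$, so it is $W(\bar B_\infty)\otimes_{W(\F)}\cO_F$. Its generic fiber over $C$ is the perfectoid
cover $B_\infty\sim\varprojlim B_n$, and its tilt is obtained from $\bar B_\infty$ by extending scalars to
$C^\flat$. We identify $B_\infty$ with its tilt. Thus it is the limit of two towers of rigid analytic groups,
$$B_\infty\sim\varprojlim B_n,\qquad B_\infty\sim\varprojlim B'_n,\qquad
B'_n=(\bar B_n\otimes_\F C^\flat)^{an}.$$
On the second tower, the Galois group acts only through $C^\flat$. Quasicompact open subsets of $B_\infty$, and
their finite \'etale covers, descend to a finite level of either tower.

We write $\cO\supset\cO^+$ for the structure sheaves in characteristic $\ell$, and choose $\varpi\in C^\flat$
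with $|\varpi^\sharp|=|\ell|$. For a subset $\bar O$ of some $\bar B_n$, let $\tube{\bar O}\subset B_\infty$ be
its preimage under specialization. It is affinoid perfectoid if $\bar O$ is affine open. At each level of
either tower exactly one point, the {\it Gauss point}, specializes to the generic point. Let
$\eta\in B_\infty$ be their limit. Put $F_1=W(\overline\K)\otimes_{W(\F)}F$, and let $C_1\supset C$ be its
completed algebraic closure. This gives a geometric point $\bar\eta\colon\Spa C_1^\flat\to B_\infty$ above
$\eta$.

\medskip
Remark 3) Let $S=\Spa(A,A^+)$ be affinoid perfectoid over $C^\flat$. On the pro-\'etale site of
$B_\infty\times S$ put
$$\cE^+=R\varprojlim_N\ j_!\cL\otimes W_m(\cO^+)/[\varpi]^N,\qquad\cE=\cE^+[1/[\varpi]] .$$
Over the preimage $U_\infty$ of $U$ we have $\cE=\cL\otimes W_m(\cO)$. Lemma~\ref{almost}(b) and d\'evissage show
that $R\Gamma(B_\infty\times S,\cE^+)$ is almost isomorphic to the $[\varpi]$-adic completion of
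$R\Gamma(B_\infty,j_!\cL)\otimes W_m(A^+)$. As $\Z/\ell^m$ is self-injective, $\xi$ is a morphism
$R\Gamma(B_\infty,j_!\cL)\to\Z/\ell^m[-d]$. So it induces $W_m(A)$-linear maps
$$\xi_S\colon H^d(B_\infty\times S,\cE)\longrightarrow W_m(A).$$
They are functorial in $S$, Galois equivariant, and compatible as $m$ varies. For $m=1$ and $A=C^\flat$, the map
$\xi_S$ is nonzero, and it is bounded on the image of $H^d(B_\infty,\cE^+)$.

\medskip
Remark 4) Let $O\subset B_\infty\times S$ be open, let $e\in H^0(O,\cE)$, and let $f_1,\dots,f_d\in\cO(O)$ have a
common zero locus $\Phi$ that is closed in $B_\infty\times S$. Then $e/([f_1]\cdots[f_d])$ is a \v Cech cocycle for
the cover of $O\setminus\Phi$ by the sets $f_i\neq0$. Its boundary in $H^d_\Phi(O,\cE)$ defines by excision a class in
$H^d(B_\infty\times S,\cE)$. We denote the value of $\xi_S$ on this class by $\Res[e/f]$. It depends only on the germs
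of $e$ and $f$ along $\Phi$, and it vanishes if $e$ is a multiple of some $[f_i]$.

\medskip
Remark 5) Choose $d$ ample divisors on the special fiber $\bar B$ of $B$ whose intersection $\Sigma$ is finite and misses
the reduction of $B\setminus U$. Choose an affine open $\bar O\supset\Sigma$ that also misses this reduction, and on which
the divisors have equations $f_1,\dots,f_d$.

A {\it domain} is a connected quasicompact open $D\subset U^{an}$ whose preimage $D_\infty$ contains $\tube{\bar O}$. The
space $U^{an}$ is the filtered union of the domains. Each $D_\infty$ is connected, since $\eta$ is the only point above the
Gauss point. For large $n$, it is the preimage of a connected quasicompact open $D'_n\subset B'_n$, and $\cL$ descends to a
local system $\cL_n$ on $D'_n$. We take the $\cL_n$ compatible in $n$. Two such choices agree for large $n$.

\medskip
{\it Strategy of proof}. We attach to $\xi$ a Cauchy transform $h$. We show that $h$ is nonzero and that its value at
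$\bar\eta$ is algebraic over $\K$. Analytic continuation then identifies a quotient of $\cL$ with a local system coming from
the special fiber. The ramification locus of the latter contains no full fiber of $B_\infty\to B_n$, and this gives $(*)$.

Let $D$ be a domain, let $n$ be large, and let $x=(x_1,\dots,x_d)$ be \'etale coordinates on a nonempty Zariski open subset of
$\bar B_n$. Let $D'_{n,x}\subset D'_n$ be the corresponding dense Zariski open subset. Consider a morphism
$z\colon S\to D'_{n,x}$ and a section $v$ of $z^*\cL_n$. The graph of $z$ is closed in $B'_n\times S$. On a small open
neighbourhood of it, the graph is the zero locus of $x-x(z)$, and $v$ extends to a section of $\cL_n$. Pulling back to
$B_\infty\times S$, we define
$$h(v)=\Res\bigl[v/(x-x(z))\bigr]\ \in\ W_m(A).$$
This is additive in $v$ and functorial in $S$. So $h$ is a morphism $\cL_n\to W_m(\cO)$ of sheaves on the perfectoid spaces over
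$D'_{n,x}$. Its reduction modulo $\ell$ is the transform for $m=1$. Let $h_{\bar\eta}\colon\cL_{\bar\eta}\to W_m(C_1^\flat)$ be
its value at $\bar\eta$.

\begin{Lemma}\label{nonzero}
For every domain $D$ and all large $n$, there are coordinates $x$ for which $h_{\bar\eta}$ is nonzero modulo $\ell$.
\end{Lemma}

{\it Proof}. We may assume $m=1$, and we take $A=C^\flat$. By lemma~\ref{almost}(a), $\cE$ has no higher cohomology on the
preimage of an affine open subset of $\bar B$. As $\bar B\setminus\Sigma$ is covered by $d$ affine opens,
$H^d(\tube{\bar B\setminus\Sigma},\cE)=0$. So every class in $H^d(B_\infty,\cE)$ comes from cohomology with support in
$\tube{\Sigma}$. We compute the latter on $\tube{\bar O}$ by the \v Cech complex of $f_1,\dots,f_d$. With $f=f_1\cdots f_d$, this
gives a surjection
$$\partial_f\colon H^0(\tube{\bar O_f},\cE)\longrightarrow H^d(B_\infty,\cE).$$
The map $\partial_f$ is also defined for $\cE^+$. So $\xi_S\partial_f$ is a continuous nonzero linear form.

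Let $O'_n\subset D'_n$ be the affinoid whose preimage is $\tube{\bar O}$. Let $E_n$ be the module of sections of the vector bundle
$\cL_n\otimes\cO_{O'_n}$ on this rigid space. The union of the $E_n[1/f]$ is dense in $H^0(\tube{\bar O_f},\cE)$. Hence
$\xi_S\partial_f(e/f^N)\neq0$ for some $N$, some $n_0$ and some $e\in E_{n_0}$.

Let $n\geq n_0$, and let $\Sigma_n\subset\bar B_n$ be the preimage of $\Sigma$. The class $\partial_f(e/f^N)$ is the product of $e$
with the pullback of a class in $H^d_{\Sigma_n}(\bar B_n,\cO_{\bar B_n})$. This local cohomology group is spanned over $\F$ by the
classes of $x^{-\nu-1}=\prod x_i^{-\nu_i-1}$. Here $\nu\in\Z_{\geq0}^d$, and $x$ is a regular system of parameters at a point
$b\in\Sigma_n$. So $\xi_S\partial_x(e\,x^{-\nu-1})\neq0$ for some $b$, $x$ and $\nu$. The map $\partial_x$ is defined like
$\partial_f$, using a small affine neighbourhood of $b$ on which $x$ is \'etale and vanishes only at $b$.

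For $t\in(C^\flat)^d$ with all $|t_i|<1$, let $z_t\in B'_n(C^\flat)$ be the point that reduces to $b$ and has coordinates $t$. By
continuity,
$$\Res[e/(x-t)]=\xi_S\partial_x\Bigl(e\big/\prod(x_i-t_i)\Bigr)
=\sum_\nu t^\nu\,\xi_S\partial_x(e\,x^{-\nu-1}).$$
This power series is nonzero, so it does not vanish at some $t$. Near $z_t$, write $e=\sum e_iv_i$ with sections $v_i$ of $\cL_n$
and rigid analytic functions $e_i$. As $e_i-e_i(z_t)$ lies in the ideal generated by $x-t$, the left side equals
$\sum e_i(z_t)\,h(v_i)(z_t)$. So $h$ is not identically zero. Lemma~\ref{identity}, applied to a connected cover of $D'_{n,x}$ that
trivializes $\cL_n$, shows that $h_{\bar\eta}\neq0$. \qed

\begin{Lemma}\label{algebraic}
There is a finite Galois extension $\K'/\K$, independent of $D$, $n$ and $x$, such that $h_{\bar\eta}$ takes values in $W_m(\K')$.
\end{Lemma}

{\it Proof}. Take $S=\Spa C_1^\flat$ and $z=\bar\eta$. The group $\Gal(\overline F_1/F_1)$ acts on $B_\infty\times S$, which is the
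tilt of the perfectoid cover over $C_1$, through its action on $C_1$. The point $z\in\bar B_n(C_1^\flat)$ is defined over
$\overline\K$, so this group fixes $z$ and the functions $x-x(z)$.

The fiber $\Phi\subset B_\infty\times S$ above $z$ is a profinite set of points of $\bar B_\infty(\overline\K)$. By remark 2, it is
obtained by base extension from a profinite set of $F_1$-points of the tower over $F$. They all lie above the Gauss point, hence
above $U_0$. Since $\cL$ is defined over $F$, a section of $\cL$ on $\Phi$ is defined over a finite extension $F_2$ of $F_1$. Apply
this to the section given by $v\in\cL_{\bar\eta}$. The invariance of $\xi$ then shows that $\Gal(\overline F_1/F_2)$ fixes
$h_{\bar\eta}(v)$.

By the theorem of Ax--Sen--Tate, the invariants of this group in $C_1^\flat$ are the compatible systems of $\ell$-power roots in
$F_2$. As $F_2$ is discretely valued, these are the Teichm\"uller representatives. So $h_{\bar\eta}(v)\in W_m(\overline\K)$.

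Finally, $h_{\bar\eta}$ is equivariant for the absolute Galois group of the completed residue field of $\eta$, by functoriality. This
group surjects onto $\Gal(\overline\K/\K)$. Let $\K'\subset\overline\K$ be the fixed field of the kernel of its action on
$\cL_{\bar\eta}$. \qed

\begin{Lemma}\label{dense}
Every open subgroup $T'$ of $T_\ell B\subset B_\infty(C)$ has Zariski dense image in each $\bar B_n(C^\flat)$.
\end{Lemma}

{\it Proof}. Suppose not. After shrinking $T'$ to some $\ell^eT_\ell B$, there is a nonzero abelian quotient $B''$ of
$\bar B_n\otimes C^\flat$ such that $B_\infty\to B''$ is $T'$-invariant. Let $u\neq0$ be a rational function on $B''$ that is regular
and zero at the origin. The untilted functions $(u^{1/\ell^i})^\sharp$ are $T'$-invariant. So they are rigid analytic functions near
$0\in B_e$ [S1, cor.~6.19]. Then $u^\sharp$ vanishes to infinite order at $0$, and hence near $0$. So $u$ vanishes on a nonempty open
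subset of $B_\infty$, and therefore on a nonempty open subset of some $B'_{n'}$. This contradicts $u\neq0$. \qed

\medskip
{\it Proof of proposition~\ref{local}}. The extension $\K'/\K$ comes from a finite \'etale Galois cover of
$\bar B_{n_1}\setminus\bar Z$, for some $n_1$ and some proper closed subset $\bar Z$. An upper index $\circ$ will mean that the preimage
of the analytic subset $(\bar Z\otimes C^\flat)^{an}\subset B'_{n_1}$ is removed. Recall that a connected smooth rigid space stays
connected when a nowhere dense analytic subset is removed.

For a domain $D$, let $\Pi_D$ be the image of $\pi_1((D'_n)^\circ,\bar\eta)$ in the finite group
${\rm Aut}(\cL_{\bar\eta})\times\Gal(\K'/\K)$, for $n$ so large that this image no longer shrinks. The groups $\Pi_D$ increase with $D$.
Fix $D$ such that $\Pi=\Pi_D$ is the largest of them, and take $n$ and $x$ from lemma~\ref{nonzero}. By lemma~\ref{algebraic} we get a
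homomorphism
$$\psi=h_{\bar\eta}\colon\ \cL_{\bar\eta}\longrightarrow W_m(\K').$$
Its image contains a unit, so it is not killed by $\ell^{m-1}$.

We claim that $\psi$ is $\Pi$-equivariant. For large $n'$, the components of the finitely many Witt vectors $\psi(v)$ are rational
functions on the pullback of our cover to $\bar B_{n'}$. Let $Y$ be the connected $\Pi$-cover of $(D'_{n'})^\circ$, pointed by
$\bar\eta$. After removing a $\Pi$-stable nowhere dense analytic subset, both $\psi(v)$ and $h(v)$ are Witt vectors of functions on the
completed perfection of $Y$. They agree at $\bar\eta$, so they are equal by lemma~\ref{identity}. But $v\mapsto h(v)$ is
$\Pi$-equivariant, because $h$ is a morphism of sheaves. This proves the claim.

As $\Pi$ surjects onto $\Gal(\K'/\K)$, the image of $\psi$ defines a local system ${\cal N}$ on $\bar B_{n_1}\setminus\bar Z$. By the
maximality of $\Pi$, the map $\psi$ extends to a surjection $\cL\to{\cal N}$ on $D_\infty^\circ$ for all larger domains $D$. These
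surjections come from connected finite levels and agree at $\bar\eta$, so they glue over $U_\infty^\circ$. Since $\pi_1((D'_n)^\circ)$
surjects onto $\pi_1(D'_n)$, the kernel extends to a local subsystem of $\cL$ on $U_\infty$. By lemma~\ref{descent}, it descends to some
$U_e^{an}$. There it is algebraic, since connected covers of $U_e$ have connected analytifications. Let ${\cal Q}$ be the quotient of
$\cL$ by this subsystem. It is a local system on $U_e$, not killed by $\ell^{m-1}$, and ${\cal Q}\cong{\cal N}$ on $U_\infty^\circ$.

It remains to show that ${\cal Q}$ is unramified at every point $y\in B_e(C)$. By lemma~\ref{dense}, $y$ has a lift
$\tilde y\in B_\infty(C)$ whose image in $B'_{n_1}$ lies outside $\bar Z\otimes C^\flat$. Then ${\cal N}$ is defined and constant near
$\tilde y$. So it is constant on the preimage in $B_\infty$ of a polydisc $\Delta\subset B_{e'}$ around the image of $\tilde y$, for some
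$e'\geq e$. Thus ${\cal Q}$ is constant on the preimage of the connected space $\Delta\cap U_{e'}$. By lemma~\ref{descent}, it is constant
on $\Delta'\cap U_{e''}$, where $\Delta'$ is the preimage of $\Delta$ in some $B_{e''}$.

Let $\tilde B\to B_e$ be the normalization in the Galois cover of $U_e$ defined by ${\cal Q}$. It has a section over
$\Delta'\cap U_{e''}$. As $\tilde B$ is finite over $B_e$, this section extends over $\Delta'$ by the Riemann extension theorem for
bounded functions. The map $\Delta'\to B_e$ is \'etale and its image contains $y$. So $\tilde B$ has a section over the completed local
ring of $y$. Being Galois, it is \'etale over $y$. This proves $(*)$, and with it the proposition. \qed

\bigskip
\centerline{\bf Appendix}

\bigskip
The first two lemmas concern the ring $\Omega=\Z_\ell[[T]]$.

\begin{Lemma}\label{measure}
If a closed subgroup $S\subset GL(T)$ has no finite orbit on $T\setminus\{0\}$, then $\Omega^S=\Z_\ell$.
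\end{Lemma}

{\it Proof}. View $\nu\in\Omega^S$ as a measure on $T$, and let $O=t+\ell^nT$ with $0\notin O$. The elements of $S$ that are trivial modulo
$\ell^n$ form an open pro-$\ell$ subgroup. It preserves $O$ and has only infinite orbits there. Given $e$, compactness provides $n'$ such
that all its orbits on $O/\ell^{n'}T$ have at least $\ell^e$ elements. So $\ell^e$ divides $\nu(O)$. Hence $\nu(O)=0$, and $\nu$ is supported
at $0$. \qed

\medskip
The next lemma uses the integral logarithm of Coleman, Oliver and Taylor.

\begin{Lemma}\label{log}
The map ${\rm Log}(u)=\ell^{-1}\log(u^\ell/[\ell]u)$ is a $GL(T)$-equivariant isomorphism of groups $1+I^2\to I^2$.
\end{Lemma}

{\it Proof}. We have $u^\ell\equiv[\ell]u$ modulo $\ell$, so ${\rm Log}(u)\in\Omega$. Expansion in power series shows that ${\rm Log}$ maps
$1+I^j$ to $I^j$, and induces multiplication by $1-\ell^{j-1}$ on $I^j/I^{j+1}$. For $j\geq2$ this is a unit, and $\Omega$ is $I$-adically
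complete. \qed

\medskip
For the remaining lemmas we keep the notation of remarks 2 and 3.

\begin{Lemma}\label{almost}
Let $\cG$ be a constructible $\F_\ell$-sheaf on the variety $B$.

(a) For $\bar O\subset\bar B$ affine open, $H^i(\tube{\bar O},\cG\otimes\cO^+/\varpi)$ is almost zero for $i>0$.

(b) The map $R\Gamma(B_\infty,\cG)\otimes A^+/\varpi\to R\Gamma(B_\infty\times S,\cG\otimes\cO^+/\varpi)$ is an almost isomorphism.
\end{Lemma}

{\it Proof}. First let $\cG=p_*\F_\ell$ for a finite morphism $p\colon Y\to B$. Then we are computing the cohomology of $\cO^+/\varpi$ on the
pullback $Y_\infty$ of $Y$ to $B_\infty$. The perfectoidization of a finite algebra over a perfectoid ring is perfectoid [BS, thm.~10.11]. So
the part of $Y_\infty$ above $\tube{\bar O}$ is affinoid perfectoid, which gives (a). A \v Cech complex reduces (b) to the case $A=C^\flat$.
That case is the limit over $n$ of the primitive comparison theorem for the proper schemes $Y\times_BB_n$ [S2, thm.~3.13]. Every $\cG$ has a
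right resolution by such sheaves, so (b) holds in general.

A closed subscheme of $Y$ induces an almost surjection on the rings $\cO^+$ of these affinoid perfectoids [BS, thm.~7.4, rem.~7.5]. By
Zariski's main theorem, (a) therefore holds for $u_!\F_\ell$, where $u$ is \'etale, separated and of finite type. Every $\cG$ has a left
resolution by such sheaves. Moreover, the groups in (a) are limits of \'etale cohomology groups of $d$-dimensional affinoids, so they vanish for
$i>2d$ [Hu, cor.~2.8.3]. Descending induction on $i$ proves (a). \qed

\begin{Lemma}\label{identity}
Let $Y$ be a connected rigid space that is finite \'etale over an open subset of $B'_n$ on which coordinates $x$ from $\bar B_n$ are \'etale. A
function on the completed perfection of $Y$ that vanishes at a point $y$ above the Gauss point is zero.
\end{Lemma}

{\it Proof}. Since $x$ is \'etale, the completed perfection is obtained from $Y$ by adjoining the $\ell$-power roots of the $x_i$ and
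completing. So a function on it has a unique expansion $\sum x^\alpha u_\alpha$, where $\alpha$ runs through $(\Z[1/\ell]\cap[0,1))^d$ and the
$u_\alpha\in\cO(Y)$ tend to zero locally. The same description holds for the completed residue field of $y$, which is finite separable over that of
the Gauss point of affine space. So vanishing at $y$ means that $u_\alpha(y)=0$ for all $\alpha$. The point $y$ lies on no proper analytic subset of
the connected smooth space $Y$. Hence all $u_\alpha$ are zero. \qed

\begin{Lemma}\label{descent}
Let $O\subset B_n$ be a connected open subspace, not necessarily quasicompact, and let $Y\to O$ be finite \'etale. Then every section of $Y$ over the
preimage $O_\infty\subset B_\infty$ is defined over the preimage of $O$ in some $B_{n'}$.
\end{Lemma}

{\it Proof}. On one geometric fiber of the torsor $O_\infty\to O$, the section is a locally constant function. So it is invariant there under an open
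subgroup $T'\subset T_\ell B$. For $t\in T'$, the locus where the section differs from its translate by $t$ is open and closed. Its image in $O$ is open
and closed and misses a point, so it is empty. Thus the section is $T'$-invariant, and it descends. \qed

\bigskip
\centerline{\bf References}

\bigskip
\begingroup\parindent0pt\parskip4pt

[BBD] Beilinson A., Bernstein J., Deligne P., {\it Faisceaux pervers}, Ast\'erisque 100 (1982)

[Bl] Blakestad C., Gvirtz-Chen D., Heuer B., Shchedrina D., Shimizu K., Wear P., Yao Z., {\it Perfectoid covers of abelian varieties}, arXiv:1804.04455

[Bo] Bogomolov F., {\it Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980)

[BS] Bhatt B., Scholze P., {\it Prisms and prismatic cohomology}, Ann. of Math. 196 (2022)

[BSS] Bhatt B., Schnell C., Scholze P., {\it Vanishing theorems for perverse sheaves on abelian varieties, revisited}, Selecta Math. 24 (2018)

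[Co] Coleman R., {\it Division values in local fields}, Invent. Math. 53 (1979)

[De] Debarre O., {\it Complex tori and abelian varieties}, SMF/AMS Texts and Monographs 11 (2005)

[EK] Esnault H., Kerz M., {\it \'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021)

[Fa] Faltings G., {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983)

[FFK] Forey A., Fres\'an J., Kowalski E., {\it Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961

[GL] Gabber O., Loeser F., {\it Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996)

[Hu] Huber R., {\it \'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg (1996)

[JKLM] Javanpeykar A., Kr\"amer T., Lehn C., Maculan M., {\it The monodromy of families of subvarieties on abelian varieties}, arXiv:2210.05166

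[Ka] Katz N., {\it Convolution and equidistribution}, Ann. of Math. Studies 180 (2012)

[KLM] Kr\"amer T., Litt D., Maculan M., {\it $E_6$-local systems from cubic threefolds}, arXiv:2604.20970

[Kr] Kr\"amer T., {\it Cubic threefolds, Fano surfaces and the monodromy of the Gauss map}, Manuscripta Math. 149 (2016)

[KrW] Kr\"amer T., Weissauer R., {\it Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015)

[KrW2] Kr\"amer T., Weissauer R., {\it On the Tannaka group attached to the theta divisor of a generic principally polarized abelian variety}, arXiv:1309.3754

[Li] Liu H., {\it Normality of monodromy group in generic convolution group}, arXiv:2501.14052

[LS] Lawrence B., Sawin W., {\it The Shafarevich conjecture for hypersurfaces in abelian varieties}, arXiv:2004.09046

[Mo] Monsky P., {\it On $p$-adic power series}, Math. Ann. 255 (1981)

[MW] {\it Mordell--Weil groups over unramified abelian extensions of function fields}, preprint, arXiv:2612.22835

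[Q] Qiu C., {\it The Manin--Mumford conjecture and the Tate--Voloch conjecture for a product of Siegel moduli spaces}, arXiv:1903.02089

[Ri] Ribet K., {\it Torsion points of abelian varieties in cyclotomic extensions}, appendix to a paper of Katz and Lang, Enseign. Math. 27 (1981)

[RS] Roy Choudhury A., Shuddhodan K.V., {\it Artin vanishing along the $\ell$-adic tower of an abelian variety}, arXiv:2609.35404

[S1] Scholze P., {\it $p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013)

[S2] Scholze P., {\it Perfectoid spaces: a survey}, Current Developments in Mathematics 2012

[Sb] Serban V., {\it An infinitesimal $p$-adic multiplicative Manin--Mumford conjecture}, J. Th\'eor. Nombres Bordeaux 30 (2018)

[Sch] Schnell C., {\it Holonomic D-modules on abelian varieties}, Publ. Math. IH\'ES 121 (2015)

[Se] Serre J.-P., {\it Abelian $\ell$-adic representations and elliptic curves}, Benjamin (1968)

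[W] Weissauer R., {\it Vanishing theorems for constructible sheaves on abelian varieties over finite fields}, Math. Ann. 365 (2016)

[W2] Weissauer R., {\it Why certain Tannaka groups attached to abelian varieties are almost connected}, arXiv:1207.4039

\endgroup
\end{document}
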